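\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ser}[2]{#1(\!(#2)\!)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\note}[1]{\smallskip\noindent\textit{#1.}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\title{Rational and elliptic centralizers in the free skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the centralizers of nonscalar elements in the free skew field over a perfect field. They are the rational function field and the function fields of elliptic curves: every elliptic curve occurs, and no curve of higher genus does. As a consequence, we extend Bergman's centralizer theorem to the group algebra of a free group, where each such centralizer is a polynomial or Laurent polynomial ring in one variable.
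\end{abstract}

\section*{Introduction}

In 1969, Bergman \cite{Ber1} proved that the centralizer of a nonscalar element of a free associative algebra is a polynomial ring in one variable. This paper concerns the same problem for two larger rings, the group algebra $KG$ of a free group and the free skew field $F$ of noncommutative rational functions. Once inverses are allowed, elements can commute for reasons that are hard to see in their expressions.

Cohn \cite{Coh1} showed that the centralizer of a nonscalar element of $F$ is commutative, and he conjectured that it is always a rational function field $K(t)$. Schofield \cite{Sch} showed that it is the function field of a curve. Recently Derksen and Vol\v ci\v c \cite{DerVol} refuted Cohn's conjecture, using a nonlinear involution of $F$ to find a centralizer which is not rational. This leaves the problem of deciding which curves occur. For $KG$, Miasnikov \cite{Mia} proved that the centralizer is the coordinate ring of a nonsingular curve, without determining the curve. We know of no earlier bound on the genus in either case. We solve both problems over a perfect field $K$ (Theorems \ref{thm:field} and \ref{thm:group}):
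\begin{center}\begin{minipage}{.86\textwidth}
\textit{the centralizers of nonscalar elements of $F$ are, up to isomorphism, exactly $K(t)$ and the function fields of the elliptic curves over $K$; the centralizer of a nonscalar element of $KG$ is $K[t]$ for some $t\in KG$, or $K[w,w^{-1}]$ for some $w\in G$.}
\end{minipage}\end{center}

The elliptic curves can be written down. For example, let $x,y$ be free variables and $a,b$ scalars, and put
$$
c=xy-yx,\qquad \lambda=(y^2-x^3-ax-b)\,c^{-1},\qquad
X=\lambda^2-x-cxc^{-1},\qquad Y=X\lambda-\lambda x+y .
$$
Then $XY=YX$ and $Y^2=X^3+aX+b$. The existence of a nonrational centralizer is the discovery of Derksen and Vol\v ci\v c. On this side of the problem we offer a single formula for all elliptic curves. Our main contributions are the exclusion of higher genus from $F$ and of genus one from $KG$.

Lauve \cite{Lau} proves relations among the quasi-Pl\"ucker coordinates of Gelfand and Retakh \cite{GelRet} in the free skew field, and then specializes them to quadratic relations in a setting where they can be recognized, that of $q$-generic matrices. Our argument has two parts, one of which uses a similar specialization. First, the elements $\lambda$ and $X$ above come from a quasi-Pl\"ucker coordinate and a quasideterminant, and a $q$-generic specialization shows that $X$ is not constant. Second, we attach to any centralizer, of genus $g$, two $r$-dimensional spaces of noncommutative coordinates. The residue theorem gives at least $r^2(g-1)+r$ bilinear relations between them. On specializing to leading monomials, we find that there is room for only $(r-1)^2$.

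Section \ref{sec:review} collects the known facts that we use, and Section \ref{sec:elliptic} constructs the elliptic curves. The upper and lower bounds on the number of relations are prepared in Sections \ref{sec:monomial} and \ref{sec:generic}. Section \ref{sec:main} compares them and proves the two theorems.

The following conventions hold throughout.
\begin{itemize}
\item[] $K$ is a perfect field, of any characteristic, and $\otimes$ means $\otimes_K$. The word \emph{field} means commutative field.
\item[] $G$ is the free group and $F$ the free skew field over $K$ on $x_1,\dots,x_m$, where $m\ge2$. We set $x_0=1$. A matrix is \emph{linear} if its entries lie in the span of $x_0,\dots,x_m$.
\item[] For $u\in F$, the centralizer of $u$ in $F$ is $C(u)$.
\item[] For an integer $n$, we write $n_+=\max(n,0)$.
\end{itemize}

\section{Review of the Free Setting}\label{sec:review}

\subsection{Quasideterminants}

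Let $A$ be a square matrix over a skew field, and let $A^{ij}$ be the result of deleting row $i$ and column $j$. When $A^{ij}$ is invertible, the \emph{quasideterminant} $|A|_{ij}$ is the Schur complement of $A^{ij}$ in $A$. \emph{Quasi-Pl\"ucker coordinates} are the ratios of quasideterminants which, by Cramer's rule, express one row of a matrix in terms of a basis of rows \cite{GelRet,Lau}.

We need three standard facts, valid over any ground field. See \cite[Chapters 4 and 6]{Coh2}, and also \cite{ForReu} for the third.

\begin{prop}[Properties of the Free Skew Field]\label{prop:free}\leavevmode
\begin{enumerate}
\item A rational expression which is zero in $F$ is zero at every tuple of elements of a division $K$-algebra at which it is defined.
\item Every $u\in F$ has the form $\mathbf c\Lambda^{-1}\mathbf b$, where $\Lambda$ is a linear matrix invertible over $F$, and $\mathbf c$, $\mathbf b$ are a row and a column over $K$.
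\item A square linear matrix $\sum\Lambda_ix_i$ fails to be invertible over $F$ if and only if there are $K$-subspaces $A',B'$ with $\Lambda_iA'\subseteq B'$ for all $i$ and $\dim B'<\dim A'$.
\end{enumerate}
\end{prop}

\subsection{Malcev--Neumann Series}

Fix a total order on $G$ invariant under left and right multiplication. The formal series with well-ordered support form a skew field $\ser KG$. The least element in the support of a nonzero series is its \emph{leading monomial}, and leading monomials multiply.

\begin{thm}[Lewin \cite{Lew}]
The skew subfield of $\ser KG$ generated by $KG$ is $F$.
\end{thm}

For a field $L\supseteq K$, the map $L\otimes\ser KG\to\ser LG$ is injective. Hence $L\otimes F$ is a subring of the free skew field $F_L$ over $L$. If $L$ is algebraic over $K$, this subring is a union of domains of finite dimension over $F$, so it is a skew field and equals $F_L$.

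\begin{thm}[Bergman \cite{Ber2}; see also {\cite[\S1.5]{Coh3}}]\label{thm:conj}
If $u\in\ser KG$ has leading monomial $g$, there is $\gamma\in\ser KG$ with leading term $1$ such that the support of $\gamma^{-1}u\gamma$ lies in the centralizer of $g$ in $G$.
\end{thm}

The next statement contains Cohn's commutativity theorem.

\begin{cor}\label{cor:conj}
Let $u\in F\setminus K$. There are a maximal cyclic subgroup $H\subset G$ and a nonzero $\gamma\in\ser KG$ with $\gamma^{-1}C(u)\gamma\subseteq\ser KH$. In particular, $C(u)$ is a field, $u$ is transcendental over $K$, and $C(u)$ has a discrete valuation with residue field $K$.
\end{cor}

\begin{proof}
Subtracting a scalar, assume that the leading monomial $g$ of $u$ is not $1$. Its centralizer $H$ in $G$ is maximal cyclic, so $\ser KH$ is a field of Laurent series in one variable. By Theorem \ref{thm:conj}, some $u'=\gamma^{-1}u\gamma$ lies in $\ser KH$ and has leading monomial $g$. Suppose that $z$ commutes with $u'$, and write $z=z'+z''$ with $z'$ supported in $H$ and $z''$ outside $H$. Then $z''$ commutes with $u'$. If $z''\ne0$, its leading monomial commutes with $g$, which is impossible.
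\end{proof}

\section{Elliptic Setting}\label{sec:elliptic}

\subsection{A Point with Free Coordinates}

Let $E$ be the elliptic curve
$$
\eta^2+a_1\xi\eta+a_3\eta=P(\xi),\qquad P(\xi)=\xi^3+a_2\xi^2+a_4\xi+a_6,
$$
over $K$, and let $\cO_E=K[\xi,\eta]$ be its affine coordinate ring. Write $x=x_1$ and $y=x_2$, and define elements of $F$ by
\begin{gather*}
c=xy-yx,\qquad f=y^2+a_1xy+a_3y-P(x),\qquad \lambda=fc^{-1}-a_1,\\
X=\lambda^2+a_1\lambda-a_2-x-cxc^{-1},\qquad Y=X\lambda-\lambda x+y .
\end{gather*}
These have the shape of the formulas for the third point on a chord of slope $\lambda$.

\begin{prop}[Chord Formula]\label{prop:chord}
There is a $K$-algebra homomorphism $\iota:\cO_E\to F$ with $\iota(\xi)=X$ and $\iota(\eta)=Y$.
\end{prop}

\begin{proof}
We work in $R=\cO_E\otimes F$, where $\xi$ and $\eta$ are central. Put $\bar\eta=-\eta-a_1\xi-a_3$ and
$$
Q=x^2+x\xi+\xi^2+a_2(x+\xi)+a_4-a_1y .
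$$
Take the usual matrix factorization of the cubic, but with free $x$ and $y$:
$$
M=\begin{pmatrix}y-\bar\eta&x-\xi\\ Q&y-\eta\end{pmatrix},\qquad
M'=\begin{pmatrix}y-\eta&-(x-\xi)\\ -Q&y-\bar\eta\end{pmatrix}.
$$
We have $(y-\eta)(y-\bar\eta)=y^2+(a_1\xi+a_3)y-P(\xi)$ and $(x-\xi)Q=P(x)-P(\xi)-a_1(x-\xi)y$. Therefore
$$
N:=MM'=\begin{pmatrix}f&c\\ xc+cx+(\xi+a_2)c&f-a_1c\end{pmatrix}.
$$
The quasi-Pl\"ucker coordinate $N_{22}N_{12}^{-1}$ of the second column is $\lambda$, and
$$
|N|_{21}=N_{21}-N_{22}N_{12}^{-1}N_{11}=(\xi-X)\,c .
$$
Thus $N$, and hence $M$, is invertible over the skew field $F_{K(E)}\supseteq R$.

Let the matrices act on the right $R$-module $R^2$, with basis $e_1,e_2$. Since $c$ is a unit, $\coker N$ is defined by the two relations
\begin{equation}\label{eq:coker}
e_1=-e_2\lambda,\qquad e_2\xi=e_2X .
\end{equation}
So $\coker N\cong R/(\xi-X)R$, which has dimension $2$ over $F$ because $R=F[\xi]\oplus\eta F[\xi]$. As $M$ is injective, there is an exact sequence
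$$
0\to\coker M'\to\coker N\to\coker M\to0 .
$$
The automorphism $\eta\mapsto\bar\eta$ of $R$, followed by conjugation by $\mathrm{diag}(1,-1)$, takes $M$ to $M'$. The outer terms therefore have equal dimension, and $\dim_F\coker M=1$.

The relations (\ref{eq:coker}) hold in $\coker M$, so $e_2$ is nonzero there and is a basis. The commutative ring $\cO_E$ acts by $F$-linear maps, and the rule $e_2l=e_2\iota(l)$ defines a homomorphism $\iota$ with $\iota(\xi)=X$. Finally, the second column of $M$ gives
$$
0=e_1(x-\xi)+e_2(y-\eta)=e_2\bigl(-\lambda x+X\lambda+y-\iota(\eta)\bigr).\qedhere
$$
\end{proof}

\subsection{Quantum Specialization}

\begin{cor}\label{cor:embed}
The map $\iota$ extends to an embedding $K(E)\subseteq F$.
\end{cor}

\begin{proof}
Let $q$ be an indeterminate, and specialize $(x,y)$ to a $q$-generic pair, $yx=qxy$, in the skew field of fractions of the quantum plane. Then $c=(1-q)xy$ is invertible and $cxc^{-1}=qx$. The element $X$ becomes a Laurent polynomial whose term of highest degree in $x$ is a nonzero multiple of $x^4y^{-2}$. It is therefore transcendental over $K$. By Proposition \ref{prop:free}(1), so is $X\in F$. Every nonzero ideal of $\cO_E$ contains a nonzero element of $K[\xi]$, so $\iota$ is injective.
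\end{proof}

\note{Remark} One may specialize instead to the Weyl algebra, where $c=1$. For the curve $\eta^2=\xi^3+b$ in characteristic zero, this gives $X=f^2-2x$ and $Y=f^3-\frac32(xf+fx)$. Up to signs, this is Dixmier's pair of commuting operators \cite{Dix}.

\section{Monomial Setting}\label{sec:monomial}

In this section $H$ is a cyclic subgroup of $G$, possibly trivial. Each statement about left vector spaces has a mirror image for right vector spaces, with the same proof.

\subsection{Leading Cosets}

\begin{lem}\label{lem:cosets}
Let $V\subseteq\ser KG$ be a left $\ser KH$-subspace of finite dimension $r$. The leading monomials of the nonzero elements of $V$ lie in exactly $r$ cosets $Hg$.
\end{lem}

\begin{proof}
Elements with leading monomials in distinct cosets are linearly independent, so there are $r'\le r$ such cosets. Restriction of a series to these cosets is a linear map from $V$ to a space of dimension $r'$. It retains the leading term, so it is injective, and $r\le r'$.
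\end{proof}

\note{Notation} Write $V^+=Vx_0+Vx_1+\dots+Vx_m$.

\begin{prop}[Growth]\label{prop:growth}
For $V\ne0$ as above, $\dim V^+\ge m\dim V+1-\operatorname{rank}H$.
\end{prop}

\begin{proof}
Form the bipartite graph on two copies of $H\backslash G$ in which each vertex $z$ of the first copy has edges to $zx_0,\dots,zx_m$ in the second. Contracting the $x_0$-edges gives the Schreier graph of $H$, whose fundamental group is $H$. So every finite nonempty subgraph has Euler characteristic at least $1-\operatorname{rank}H$.

Let $Z$ be the set of leading cosets of $V$, and let $Z^+=\bigcup_i Zx_i$. Then
$$
|Z|+|Z^+|-(m+1)|Z|\ge1-\operatorname{rank}H .
$$
By Lemma \ref{lem:cosets}, $|Z|=\dim V$ and $|Z^+|\le\dim V^+$.
\end{proof}

\subsection{Counting Relations}

Now let $H=\langle w\rangle$ be a maximal cyclic subgroup, with $w>1$. The idea of counting intersections by least edges in an ordered tree is borrowed from Mineyev's proof of the Hanna Neumann conjecture \cite{Min}.

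\begin{lem}\label{lem:count}
For finite nonempty subsets $I,J$ of $G/H$,
$$
\sum_{g\in G}\bigl(|I\cap gJ|-1\bigr)_+\le(|I|-1)(|J|-1).
$$
\end{lem}

\begin{proof}
The Cayley tree of $G$ has an edge $(g,i)$ from $g$ to $gx_i$ for $1\le i\le m$. Order the edges first by $g$ and then by $i$. The left action of $G$ on edges is free and preserves this order. Regard elements of $\ser KG^m$ as formal sums of edges. Each nonzero one has a least edge.

Let $\pi_g$ be the signed sum of the edges on the path from $1$ to $g$, so that $\pi_{gh}=\pi_g+g\pi_h$. Define
$$
\pi(gH)=\lim_{n\to\infty}\pi_{gw^n}=\pi_g+g(1+w+w^2+\cdots)\pi_w\in\ser KG^m .
$$
This is the signed sum of the edges on the ray from $1$ to the end $gw^\infty$. The stabilizer of $w^\infty$ is $H$, so distinct cosets give distinct rays. Distinct rays share only finitely many edges, so the elements $\pi(gH)$ are linearly independent over $K$.

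Let $\Pi_I$ be the $K$-span of the differences $\pi(z)-\pi(z')$ with $z,z'\in I$. It has dimension $|I|-1$, and so its nonzero elements have exactly $|I|-1$ different least edges. Call this set of edges $\ell(I)$. Since $\pi(gz)=\pi_g+g\pi(z)$, we have $\ell(gJ)=g\,\ell(J)$. If $I\cap gJ$ is nonempty, then $\ell(I\cap gJ)\subseteq\ell(I)\cap g\,\ell(J)$. The sum in the statement is therefore at most $\sum_g|\ell(I)\cap g\,\ell(J)|$. This is at most $|\ell(I)|\,|\ell(J)|$, because the action on edges is free.
\end{proof}

\begin{prop}[Bound on Relations]\label{prop:bound}
Let $U$ be a right and $V$ a left $\ser KH$-subspace of $\ser KG$, each of finite dimension $r\ge1$. The kernel of the multiplication map $U\otimes_{\ser KH}V\to\ser KG$ has dimension at most $(r-1)^2$ over $K$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cosets}, choose bases $u_i$ of $U$ and $v_j$ of $V$, with leading monomials $f_i$ and $g_j$, such that the cosets $f_iH$ are distinct and the cosets $Hg_j$ are distinct. Put $I=\{f_iH\}$ and $J=\{g_j^{-1}H\}$.

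A tensor has a unique expression $s=\sum u_i\otimes s_{ij}v_j$ with $s_{ij}\in\ser KH$. Index the coefficients of the series $s_{ij}$ by triples $(i,h,j)$ with $h\in H$, and call $f_ihg_j$ the \emph{weight} of the triple. There are exactly $|I\cap gJ|$ triples of weight $g$. Order the triples first by weight and then by $i$.

Suppose that $s\ne0$ and $\sum u_is_{ij}v_j=0$. Consider the least triple at which $s$ has a nonzero coefficient, and let $g$ be its weight. No nonzero term $u_is_{ij}v_j$ has leading monomial below $g$, so at least two must have leading monomial $g$. Hence our triple is not the last one of its weight.

An element of the kernel is thus determined by its coefficients at the triples which are not last of their weight. By Lemma \ref{lem:count}, there are at most $(r-1)^2$ of these.
\end{proof}

\section{Generic Setting}\label{sec:generic}

In this section $K$ is algebraically closed.

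\subsection{Pencils and Atoms}

We use Cohn's torsion modules in the language of semistable quiver representations; compare \cite{Coh3,Kin}.

\begin{defn}
A \emph{pencil} $S=(A,B)$ over a field $L\supseteq K$ is a pair of $L$-vector spaces with linear maps $\phi_0,\dots,\phi_m:A\to B$. It is \emph{finite} if both spaces have finite dimension, and then its \emph{defect} is $\delta(S)=\dim B-\dim A$. A pencil is \emph{nonnegative} if all its finite subpencils have defect at least $0$. It is \emph{full} if it is finite, nonnegative and of defect $0$. The \emph{size} of a full pencil is $\dim B$.
\end{defn}

Defect is additive in exact sequences. Hence a morphism from a full pencil to a nonnegative one has full kernel and full image. Likewise, the quotient of a nonnegative pencil by a full subpencil is nonnegative, and an extension of full pencils is full. So the full pencils form an abelian category in which every object has finite length. Its simple objects are the \emph{atoms}. We shall often use that \emph{a nonzero morphism from an atom to a nonnegative pencil is injective.}

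\begin{lem}\label{lem:extend}
A full pencil remains full over every extension field $L'$ of $L$. An atom $S$ with $\End S=L$ remains an atom.
\end{lem}

\begin{proof}
The subpencils of given dimensions are the points of a projective scheme over $L$, so we may assume that $L'/L$ is finite. As a pencil over $L$, the extension $S\otimes_LL'$ is a direct sum of copies of $S$, and so is full. Restriction of scalars multiplies defects by $[L':L]$, which proves the first claim. If $S$ is an atom with $\End S=L$, the full $L$-subpencils of $S\otimes_LL'$ are the $S\otimes_LW$ for $L$-subspaces $W\subseteq L'$. Only $W=0$ and $W=L'$ are stable under $L'$.
\end{proof}

For a full pencil $S$, define
$$
\phi:A\otimes F\to B\otimes F,\qquad \phi(a\otimes f)=\sum_i\phi_i(a)\otimes x_if,\qquad T(S)=\coker\phi .
$$
Here $L$ acts on the first factor and $F$ acts on the right, so $T(S)$ is an $(L,F)$-bimodule. By Proposition \ref{prop:free}(3), $\phi$ becomes invertible over $F_L$, so it is injective. The snake lemma then shows that \emph{$T$ is exact on full pencils}. Also $T(L\otimes S')=0$ for every full pencil $S'$ over $K$.

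\note{Warning} Below, $L$ is a subfield of $F$. In $L\otimes F$, the element $l\otimes1$ is central and must not be confused with $1\otimes l$.

\subsection{The Pencil of a Centralizer}

For a subspace $V\subseteq\ser KG$, let $S(V)=(A_V,V)$ be the pencil with
$$
A_V=\Bigl\{(v_0,\dots,v_m)\in V^{m+1}:\ \sum v_ix_i=0\Bigr\},
$$
the maps $\phi_i$ being the projections. If $V$ is a left vector space over a subfield of $\ser KG$, then $S(V)$ is a pencil over that subfield. When $V$ has finite dimension,
$$
\delta(S(V))=\dim V^+-m\dim V .
$$
Every subpencil $(A',V)$ of $S(\ser KG)$ has $A'\subseteq A_V$.

\begin{lem}\label{lem:nonneg}\leavevmode
\begin{enumerate}
\item Over $K$, every nonzero finite subpencil of $S(F)$ has defect at least $1$.
\item For $H$ cyclic, $S(\ser KG)$ is nonnegative over $\ser KH$.
\item If $u\in F\setminus K$ and $L_0\subset F$ is a finite field extension of $K(u)$, then $S(F)$ is nonnegative over $L_0$. Each of its full subpencils $(A',V)$ equals $S(V)$.
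\item Every finite subset of $F$ lies in a finite-dimensional $K$-subspace $W\subset F$ with $\delta(S(W))=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are Proposition \ref{prop:growth}.

For the first claim in (3), we may take $L_0=K(u)$. Let $V$ have finite dimension over $K(u)$, let $W$ be the $K$-span of a basis, and put $W_n=W+uW+\dots+u^{n-1}W$. Then $\dim_KW_n=n\dim V$. Since $K[u]W^+$ is a free $K[u]$-module of rank $\dim V^+$, we have $\dim_KW_n^+\le n\dim V^++O(1)$. Apply (1) to $W_n$ and let $n$ grow. The second claim follows, since $A'\ne A_V$ would give $\delta(S(V))<0$.

For (4), use Proposition \ref{prop:free}(2) and block sums to find one linear invertible $n\times n$ matrix $\Lambda$ and one scalar row $\mathbf c$ such that the given elements lie in the span of the entries of $\rho=\mathbf c\Lambda^{-1}$. Let $W$ be spanned by these entries and $1$. The matrix $\binom{\Lambda}{-\mathbf c}$ defines a pencil $(K^n,K^{n+1})$ of defect $1$, which is nonnegative because the matrix is injective over $F$. The row $(\rho,1)$ annihilates this matrix, and so defines a morphism from the pencil to $S(F)$. The image has second space $W$ and defect at most $1$. Thus $\delta(S(W))\le1$, and (1) gives equality.
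\end{proof}

For the rest of the section, fix $u\in F\setminus K$ and put $L=C(u)$.

\begin{defn}
Let $L_0\subseteq L$ be a finite extension of $K(u)$. A \emph{presentation} over $L_0$ is a full pencil $S_0$ over $L_0$ such that $T(S_0)\cong F$ as an $(L_0,F)$-bimodule.
\end{defn}

A presentation over $K(u)$ always exists. Write $u=\mathbf c\Lambda^{-1}\mathbf b$, let $z=u\otimes1$, and consider the linear matrix
\begin{equation}\label{eq:present}
\begin{pmatrix}\Lambda&\mathbf b\\ \mathbf c&z\end{pmatrix}.
\end{equation}
Its lower right quasideterminant is $z-1\otimes u\ne0$, so its pencil is full. Its cokernel is the quotient of $K(u)\otimes F$ by the right ideal generated by $z-1\otimes u$, and multiplication identifies this quotient with $F$.

The proof of the next proposition is in the spirit of Schofield's work on universal localization \cite{Sch}, and it recovers his finiteness theorem.

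\begin{prop}\label{prop:axis}
Let $S_0$ be a presentation over $L_0$. One of its composition factors is isomorphic to $S(V)$, where $V\subset F$ has the following properties.
\begin{enumerate}
\item The sequence $0\to A_V\otimes F\xrightarrow{\phi}V\otimes F\xrightarrow{\beta}F\to0$ is exact, where $\beta(v\otimes f)=vf$.
\item $LV=V$. In particular, $L$ is finite over $L_0$.
\item Over $L$, the pencil $S(V)$ is an atom with endomorphism ring $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $T$ is exact, one composition factor $S=(A,B)$ of $S_0$ has $T(S)\cong F$. Restricting the quotient map $B\otimes F\to F$ to $B$ gives a nonzero morphism $S\to S(F)$. By Lemma \ref{lem:nonneg}(3), it is an isomorphism onto some $S(V)$. This proves (1).

Take nonzero elements $l\in L$ and $v\in V$. By Lemma \ref{lem:nonneg}(4), there is a $K$-subspace $W$ with $\delta(S(W))=1$ which contains $v$ and an $L_0$-basis of $lV$. The pencil $S(Kv)=(0,Kv)$ has defect $1$, so $S'=S(W)/S(Kv)$ is full over $K$ by Lemma \ref{lem:nonneg}(1). Multiplication gives a morphism
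$$
L_0\otimes S'\longrightarrow S(F)/S(V)
$$
from a full pencil to a nonnegative one. Its image $S''$ is full, and $T(S'')=0$ by exactness. The preimage of $S''$ in $S(F)$ is full as well, so it equals $S(V+L_0W)$ and contains $S(lV)$.

Now $l$ commutes with $L_0$, so $S(lV)\cong S(V)$ is an atom on which $T$ does not vanish. The morphism $S(lV)\to S''$ cannot be injective, and is therefore zero. This says that $lV\subseteq V$, which proves (2).

Subpencils over $L$ are subpencils over $L_0$, so $S(V)$ is an atom over $L$. Its endomorphism ring is a skew field, which $T$ embeds in the ring of $(L,F)$-bimodule endomorphisms of $F$. These are the left multiplications by elements commuting with $L$, that is, by elements of $L$. This proves (3).
\end{proof}

\subsection{Vector Bundles}

\note{Notation} Fix $V$ as in Proposition \ref{prop:axis}. Put $A=A_V$ and $r=\dim_LV=\dim_LA$. Let $\Gamma$ be the smooth projective curve with function field $L$. For $p\in\Gamma$, a local parameter $t$ gives an embedding $L\otimes F\subset\ser Ft$ with $t$ central.

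\begin{defn}
A \emph{model} is a pair of vector bundles $\cA,\cB$ on $\Gamma$, with generic fibers $A,V$, such that each $\phi_i$ maps $\cA$ to $\cB$ and the fiber at every point of $\Gamma$ is a full pencil over $K$.
\end{defn}

By Proposition \ref{prop:free}(3), the last condition says that, in local frames, $\phi$ is invertible over $F[[t]]$ at every point.

\begin{prop}\label{prop:model}
Models exist, and every model satisfies $\deg\cB-\deg\cA=1$.
\end{prop}

\begin{proof}
We use Langton's modifications \cite{Lan}. Begin with any bundles for which the $\phi_i$ are regular. The set of points where the fiber has a subpencil of negative defect is closed, because Grassmann bundles are proper. By Lemma \ref{lem:extend} it omits the generic point, so it is finite.

Let $p$ be one of these points. The ring $L\otimes F$ is a noetherian domain, and $\phi$ is an injective square matrix over it. So $\phi$ is invertible over its Ore skew field of fractions, and hence over $\ser Ft$. The cokernel of $\phi$ over $F[[t]]$ therefore has finite length. Choose a subpencil $(A',B')$ of negative defect in the fiber, and replace $\cA,\cB$ by the subsheaves of sections whose values at $p$ lie in $A',B'$. The length changes by $(r-\dim A')-(r-\dim B')<0$, and nothing changes away from $p$. After finitely many steps we have a model.

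Given a model and a divisor $D$, consider the sequence
\begin{equation}\label{eq:sections}
0\to H^0(\cA(D))\otimes F\xrightarrow{\phi}H^0(\cB(D))\otimes F\xrightarrow{\beta}F\to0 .
\end{equation}
It is exact on the left and in the middle, by Proposition \ref{prop:axis}(1) and the local invertibility of $\phi$. For $\deg D$ large it is also exact on the right, and both bundles have vanishing $H^1$. Riemann--Roch now gives $\deg\cB-\deg\cA=1$.
\end{proof}

\note{Remark} In (\ref{eq:sections}), $\phi$ is an $(n+1)\times n$ matrix, and so represents a point of a noncommutative Grassmannian. If $v_0,\dots,v_n$ is the chosen basis of $H^0(\cB(D))\subset V$, the quasi-Pl\"ucker coordinates of this point are the ratios $-v_i^{-1}v_j$. The elements of $V$ thus serve as its homogeneous coordinates. We next find the quadratic relations in which they take part.

\subsection{Residue Relations}

\note{Notation} Duals are taken with values in differentials: $A^\vee=\Hom_L(A,\Omega_{L/K})$, and $\cA^\vee=\mathcal Hom(\cA,\Omega_\Gamma)$. Tensor products of bundles are over $\cO_\Gamma$.

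\begin{prop}[Residue Relations]\label{prop:residue}
For any model there is a nonzero additive map $\alpha:A^\vee\to F$ such that:
\begin{enumerate}
\item $\alpha(la)=\alpha(a)\,l$ for $l\in L$ and $a\in A^\vee$;
\item $\sum_ix_i\,\alpha(\psi\circ\phi_i)=0$ for $\psi\in V^\vee$;
\item $\sum_j\alpha(a_j)\,v_j=0$ whenever $\sum_ja_j\otimes v_j\in A^\vee\otimes_LV$ is a global section of $\cA^\vee\otimes\cB$.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in A^\vee$ and $b\in V\otimes F$, define
$$
\langle a,b\rangle=\sum_{p\in\Gamma}\Res_p\,a(\phi^{-1}b)\ \in F .
$$
At each $p$, the inverse is computed over $\ser Ft$, and $\Res_p$ is the coefficient of $t^{-1}dt$. The sum is finite, since $\phi^{-1}$ is regular everywhere and $a,b$ are regular almost everywhere.

The pairing is right $F$-linear in $b$, and $\langle la,b\rangle=\langle a,lb\rangle$. If $b$ lies in $\phi(A\otimes F)$, then $a(\phi^{-1}b)$ belongs to $\Omega_{L/K}\otimes F$, and the ordinary residue theorem gives $\langle a,b\rangle=0$. Choose $b_0$ with $\beta(b_0)=1$, and set $\alpha(a)=\langle a,b_0\rangle$. By Proposition \ref{prop:axis}(1),
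$$
\langle a,b\rangle=\alpha(a)\,\beta(b).
$$
Part (1) follows. The sum in (2) is $\sum_p\Res_p\psi(b_0)$, which vanishes by the residue theorem. In (3), the differential $\sum_ja_j(\phi^{-1}v_j)$ is the contraction of a regular section with $\phi^{-1}$. It is regular at every point, so all its residues vanish.

It remains to see that $\alpha\ne0$. Choose a divisor $D$ with $H^0(\cB(D))=0$. The principal parts of $\phi^{-1}b_0$, relative to $\cA(D)$, define a class in $H^1(\cA(D))\otimes F$. Its pairing under Serre duality with $a\in H^0(\cA^\vee(-D))$ is $\alpha(a)$. If $\alpha=0$, the class vanishes, and some $a'\in A\otimes F$ has the same principal parts. Then $b_0-\phi(a')$ lies in $H^0(\cB(D))\otimes F=0$. This contradicts $\beta(b_0)=1$.
\end{proof}

\section{Generic $\leadsto$ Monomial}\label{sec:main}

\subsection{The Free Skew Field}

We now carry the residue relations into $\ser KG$ and count them there.

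\begin{prop}[Monomial Specialization]\label{prop:compare}
In the setting of Section \ref{sec:generic}, the map $\alpha$ is injective, and the genus $g$ of $\Gamma$ satisfies
$$
r^2(g-1)+r\le(r-1)^2 .
$$
In particular $g\le1$, and if $g=1$ then $r\ge3$.
\end{prop}

\begin{proof}
Take $H$ and $\gamma$ from Corollary \ref{cor:conj}. Regard $L'=\ser KH$ as an extension of $L$ by means of $l\mapsto\gamma^{-1}l\gamma$. By Proposition \ref{prop:axis}(3) and Lemma \ref{lem:extend}, the pencil $L'\otimes_LS(V)$ is an atom. The map
$$
L'\otimes_LV\to\ser KG,\qquad l'\otimes v\mapsto l'\gamma^{-1}v,
$$
defines a nonzero morphism from this atom to $S(\ser KG)$. The latter is nonnegative over $L'$ by Lemma \ref{lem:nonneg}(2), so the map is injective. Call its image $V'$.

The dual pencil $(V^\vee,A^\vee)$ also becomes an atom over $L'$, because taking annihilators matches its subpencils with those of $S(V)$ and preserves defects. By Proposition \ref{prop:residue}(1) and (2), the map
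$$
A^\vee\otimes_LL'\to\ser KG,\qquad a\otimes l'\mapsto\alpha(a)\gamma\,l',
$$
defines a nonzero morphism from this atom to the mirror image of $S(\ser KG)$, whose defining relation is $\sum x_iv_i=0$. That pencil is nonnegative by the mirror image of Proposition \ref{prop:growth}. So this map is injective too, and in particular $\alpha$ is. Call its image $U'$.

We obtain an injection
$$
A^\vee\otimes_LV\hookrightarrow U'\otimes_{L'}V',\qquad a\otimes v\mapsto\alpha(a)\gamma\otimes\gamma^{-1}v .
$$
By Proposition \ref{prop:residue}(3), it sends $H^0(\cA^\vee\otimes\cB)$ into the kernel of multiplication. Proposition \ref{prop:bound} gives $h^0(\cA^\vee\otimes\cB)\le(r-1)^2$.

On the other hand, $\cA^\vee\otimes\cB$ has rank $r^2$ and, by Proposition \ref{prop:model}, degree $r+r^2(2g-2)$. Riemann--Roch gives $h^0(\cA^\vee\otimes\cB)\ge r+r^2(g-1)$.
\end{proof}

From here on, $K$ is again any perfect field.

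\begin{thm}[Centralizers in the Free Skew Field]\label{thm:field}
An extension of $K$ is $K$-isomorphic to the centralizer of a nonscalar element of $F$ if and only if it is $K(t)$ or the function field of an elliptic curve over $K$. In particular, the function field of a curve of genus at least $2$ has no $K$-embedding in $F$.
\end{thm}

\begin{proof}
Let $u\in F\setminus K$. The centralizer of $u$ in $F_{\bar K}=\bar K\otimes F$ is $\bar K\otimes C(u)$. By Propositions \ref{prop:axis} and \ref{prop:compare}, it is a function field in one variable of genus at most $1$. Since $K$ is perfect, the same is true of $C(u)$. By Corollary \ref{cor:conj}, its curve has a $K$-rational point, so it is a projective line or an elliptic curve. Every subfield of $F$ properly containing $K$ lies in some such $C(u)$, and a subfield cannot have larger genus. This proves the last assertion.

For the converse, we show that $C(x_1)=K(x_1)$, and that $C(X)=K(X,Y)$ for the elements $X,Y$ of Section \ref{sec:elliptic}. Both equalities may be checked over $\bar K$, so assume $K=\bar K$.

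The $1\times1$ matrix $z-x_1$ is a presentation over $K(x_1)$. By Proposition \ref{prop:axis}(2), $C(x_1)=K(x_1)$.

Now let $L_0=K(X,Y)\cong K(E)$. The linear matrix
$$
\begin{pmatrix}y-\bar\eta&x-\xi&0\\ Q-x^2&y-\eta&-x\\ x&0&1\end{pmatrix}
$$
reduces by elementary operations to $M\oplus1$. By the proof of Proposition \ref{prop:chord} and by Corollary \ref{cor:embed}, it is a presentation over $L_0$. The space $V$ obtained from it satisfies
$$
r\,[C(X):L_0]=\dim_{L_0}V\le3 .
$$
As $C(X)$ contains $K(E)$, it has genus $1$. Proposition \ref{prop:compare} gives $r\ge3$, and so $C(X)=L_0$.
\end{proof}

\subsection{Free Group Algebras}

To exclude genus one in $KG$, we look at the fiber of a model at a pole of $u$. We need the usual fact that the composition factors of a reduction do not depend on the lattice.

Let $\cO$ be the local ring of a smooth curve at a $K$-point, with parameter $t$, and let $S$ be a full pencil over its fraction field. A \emph{lattice} in $S$ is a pair of $\cO$-lattices compatible with the maps $\phi_i$. Call it \emph{good} if its reduction modulo $t$ is full.

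\begin{lem}\label{lem:lattice}
The reductions of any two good lattices in $S$ have the same composition factors.
\end{lem}

\begin{proof}
After scaling, the lattices satisfy $S_1\subseteq S_2$. Each $S_j/t^nS_j$ is a full pencil over $K$, being an iterated extension of $n$ copies of $S_j/tS_j$. The map $S_1/t^nS_1\to S_2/t^nS_2$ has full kernel and cokernel, of size bounded independently of $n$. Compare the multiplicities of any atom, divide by $n$, and let $n$ grow.
\end{proof}

\begin{prop}\label{prop:rational}
If $u\in KG\setminus K$, then $C(u)\cong K(t)$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:field}, it suffices to exclude genus one, and we may assume $K=\bar K$.

List the prefixes of the reduced words in the support of $u$ as $g_0=1,g_1,\dots,g_n$, in order of length. For each $j\ge1$ there are $j'<j$ and $i$ with $g_j-g_{j'}x_i=0$ or $g_jx_i-g_{j'}=0$. Together with $g_0=1$, these equations read
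$$
(g_0,\dots,g_n)\Lambda=\mathbf c=(1,0,\dots,0),
$$
where $\Lambda$ is linear and upper triangular, with diagonal entries among $x_0,\dots,x_m$. Thus $u=\mathbf c\Lambda^{-1}\mathbf b$, where $\mathbf b$ is the column of coefficients of $u$.

Form the presentation (\ref{eq:present}), and let $S(V)$ be its composition factor from Proposition \ref{prop:axis}. Dividing the last row by $z$ gives a lattice at $z=\infty$ with reduction
$$
\begin{pmatrix}\Lambda&\mathbf b\\ 0&1\end{pmatrix}.
$$
This is triangular, so it is full and all its composition factors have size $1$. Intersect the lattice with a composition series of the presentation. The resulting sublattices are saturated, and their reductions are subpencils of defect $0$. Hence $S(V)$, as a pencil over $K(u)$, has a good lattice at $\infty$ whose reduction has only composition factors of size $1$.

Let $(\cA,\cB)$ be any model. Its direct image under $u:\Gamma\to\mathbb P^1$ gives another good lattice at $\infty$. Indeed, the reduction is an iterated extension of the fibers of the model at the poles of $u$. Fix a pole $p$. By Lemma \ref{lem:lattice}, the fiber at $p$ has only composition factors of size $1$, so it has a full subpencil of size $r-1$.

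Replace $\cA,\cB$ by the subsheaves of sections whose values at $p$ lie in this subpencil. The new fiber is an extension of full pencils of sizes $1$ and $r-1$. We therefore have a new model, and $\deg\cB$ has dropped by exactly $1$. Twisting by a line bundle also preserves models. So we can first make $\deg\cB$ positive and then lower it, to reach a model with
$$
\deg\cB=0,\qquad\deg\cA=-1 .
$$

Suppose that $\Gamma$ has genus one. Some indecomposable summand of $\cB$ has degree at least $0$. If its degree is positive, it has a nonzero section by Riemann--Roch. If its degree is $0$, it acquires one after a twist by a line bundle of degree $0$, by Atiyah \cite[Theorem 5]{Ati}. In either case there are a divisor $D$ of degree $0$ and a nonzero $v\in H^0(\cB(D))$.

The bundle $\cA^\vee(-D)$ has degree $1$, so it has a nonzero section $a$. Then $a\otimes v$ is a global section of $\cA^\vee\otimes\cB$, and Proposition \ref{prop:residue}(3) gives $\alpha(a)\,v=0$. But $\alpha$ is injective and $F$ has no zero divisors. This is a contradiction.
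\end{proof}

\begin{thm}[Centralizers in Free Group Algebras]\label{thm:group}
The centralizer in $KG$ of an element $u\notin K$ is either a polynomial ring $K[t]$ with $t\in KG$, or a Laurent polynomial ring $K[w,w^{-1}]$ with $w\in G$.
\end{thm}

\begin{proof}
Call the centralizer $R$. By Miasnikov's theorem \cite{Mia}, $R$ is the coordinate ring of a nonsingular affine curve. Its fraction field lies in $C(u)$, so it is rational by Proposition \ref{prop:rational} and L\"uroth's theorem. The curve is therefore the complement in $\mathbb P^1$ of $s\ge1$ geometric points.

The units of $\bar K\otimes R$, modulo scalars, form a free abelian group of rank $s-1$. Since $G$ is ordered, every unit of $\bar KG$ is a scalar multiple of an element of $G$. Abelian subgroups of $G$ are cyclic, so $s\le2$. If $s=1$, the missing point is rational and $R=K[t]$. If $s=2$, then $\bar K\otimes R=\bar K[w,w^{-1}]$ for some $w\in G$, and intersecting with $KG$ gives $R=K[w,w^{-1}]$.
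\end{proof}

\note{Remark} The choice of inverted elements matters. The pair $X,Y$ lies in the subalgebra of $F$ generated by $x$, $y$ and $(xy-yx)^{-1}$. So one may invert all the variables and keep genus zero, while inverting a single commutator admits every elliptic curve.

\section{Future Steps}

We have classified centralizers as fields, but not their embeddings. It is natural to ask for all the embeddings of a given $K(E)$ in $F$. Section \ref{sec:generic} turns this into a question about pairs of vector bundles on $E$, of equal rank, whose degrees differ by one.

One may also replace $F$ by the matrix ring $\mathrm M_d(F)$. The least $d$ for which the function field of a curve embeds in $\mathrm M_d(F)$ is at most the gonality of the curve. Over an algebraically closed field, Theorem \ref{thm:field} says that it equals $1$ exactly in genus $0$ and $1$. We do not know its value for a general curve of large genus.

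\end{document}
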